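# Steiner Tree and Subset TSP are polynomial when a planar rooted minor is excluded

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve Steiner Tree in time $n^{\mathrm{poly}(k)}$, where $k$ is the bidimensionality of the terminal set. This answers a question of Gorsky, Protopapas and Wiederrecht. Assuming P ≠ NP, it follows that Steiner Tree is polynomial on a class closed under rooted minors if and only if the class omits a planar rooted graph. The same holds for Directed Steiner Tree and for directed and undirected Subset TSP. The main tool is a new characterization: a terminal set has bounded bidimensionality exactly when it can be joined into a path whose union with every forest of the graph has bounded treewidth.

## 1. Introduction

A *rooted graph* $(G,K)$ is a graph with a set $K$ of *terminals*. A *rooted minor* is obtained by deleting vertices and edges, unmarking terminals, and contracting edges. A contracted vertex is a terminal if either end was. The *bidimensionality* $\operatorname{bidim}(G,K)$ is the largest $k$ such that $G$ has a minor model of the $k\times k$ grid in which every branch set meets $K$. Graph parameters of a digraph refer to its underlying simple graph. We write $n=|V(G)|$ and assume $|K|\ge2$.

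### Previous results

Steiner Tree is NP-hard on planar graphs [5]. It was known to be polynomial in the following cases.

- The number of terminals is bounded (Dreyfus and Wagner [3]).
- The graph is planar and the terminals lie on a bounded number $f$ of faces. Erickson, Monma and Veinott [4] obtained time $n^{O(f)}$, also for concave-cost flows. Kisfaludi-Bak, Nederlof and van Leeuwen [10] improved the exponent for Steiner Tree to $O(\sqrt f)$.
- The $K$-free treewidth, also called torso treewidth, is bounded (Jansen and Swennenhuis [9]).
- There is no $K_4$ minor with a terminal in every branch set (Groenland, Nederlof and Koana [8]). These authors asked which other excluded rooted minors give polynomial algorithms.

All these cases have bounded bidimensionality. Gorsky, Protopapas and Wiederrecht [7, Question 1.4] asked:

> Are there computable functions $f,g$ such that Steiner Tree can be solved in time $f(k)n^{g(k)}$ on instances of bidimensionality at most $k$?

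The closest later result I know is by Bentert, Cavallaro and Wiederrecht [1]. They decide in time $n^{2^{\mathrm{poly}(k)}}$ whether some cycle contains all terminals. Their irrelevant-vertex method preserves feasibility and does not address minimum-weight solutions.

### New results

Weights are nonnegative rationals. Running times suppress a polynomial factor in their encoding length.

**Theorem 1.** Let $D$ be a digraph with underlying graph $G$, and let $k=\operatorname{bidim}(G,K)$.

1. *(Directed Steiner Tree.)* Given arc weights, vertex weights and $r\in K$, a minimum-weight arborescence rooted at $r$ and containing $K$ can be found in time $n^{\mathrm{poly}(k)}$.
2. *(Directed Subset TSP.)* Given arc weights, a shortest closed walk visiting all of $K$ can be found in time $n^{\mathrm{poly}(k)}$.
3. *(Concave-cost flow.)* Given integer demands $b\neq0$ supported on $K$, and nondecreasing concave arc costs that vanish at $0$, a minimum-cost uncapacitated flow can be found in time $(n\|b\|_1)^{\mathrm{poly}(k)}$. We assume that the costs at integers are rational and computable in polynomial time.

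The undirected problems follow by replacing each edge with two opposite arcs.

**Theorem 2.** Let $\mathcal C$ be a class of rooted graphs closed under rooted minors. If $\mathcal C$ omits some planar rooted graph, then Steiner Tree and Subset TSP, directed or undirected, are polynomial-time solvable on $\mathcal C$. Otherwise all four problems are NP-hard on $\mathcal C$.

A *terminal path* is a path with vertex set exactly $K$. Its edges need not belong to $G$. Write $\tau(X)=\operatorname{tw}(X)+1$, with $\tau=1$ for the empty graph.

**Theorem 3.** Let $k=\operatorname{bidim}(G,K)$.

(a) In time $2^{\mathrm{poly}(k)}n^{O(1)}$ one can compute a terminal path $P$ such that
$$\tau(H\cup P)\le \mathrm{poly}(k)\cdot\tau(H)\qquad\text{for every subgraph } H\subseteq G.$$

(b) For every terminal path $P$, some forest $H\subseteq G$ has $\tau(H\cup P)\ge\lfloor k^{1/4}\rfloor/2$.

### Method and credit

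Our decomposition resembles the one in McFarland's treatment of integer programs [13], which builds on [9]. He marks the troublesome variables as roots and excludes a rooted grid. This gives a subtree $J$ of a tree decomposition that covers the roots. Each bag of $J$ has a small *strong protector* containing its roots and its adhesion sets. The rest of the graph is root-free, and dynamic programming only has to remember the protectors.

Small protectors force bounded $K$-free treewidth, so they fail already for a grid with terminals along one side. We borrow his term but let a protector be an unbounded set made of apices and vortices, as supplied by the structure theorem of [14, 7]. The main new step is to thread one terminal path through all the protectors. The dynamic program then remembers a few intervals of this path.

Dynamic programming over intervals comes from [4] and from Klein and Marx [11], who bound the treewidth of the union of an optimal tour and a reference tour in planar graphs. Lemma 5 is in the spirit of the bounds on vortices in [15]. Uncrossing a directed tour into a cactus-like form appears for planar graphs in [12].

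## 2. Tools

We use the following standard facts.

- The parameter $\tau$ is minor-monotone, and deleting a vertex or an edge lowers it by at most one.
- The $a\times a$ grid has $\tau\ge a$.
- If all adhesion sets of a tree decomposition of $X$ are cliques, then $\tau(X)$ is the maximum of $\tau$ over the subgraphs induced by the bags.

A *model of $X$ in $X'$ with congestion $c$* assigns to each $v\in V(X)$ a nonempty connected set $M_v\subseteq V(X')$. We require that $M_u\cup M_v$ is connected for each edge $uv$, and that each vertex of $X'$ lies in at most $c$ of the sets.

**Lemma 4** (folklore). If such a model exists, then $\tau(X)\le c\,\tau(X')$.

*Proof.* In a tree decomposition of $X'$, replace each bag $B$ by $\{v:M_v\cap B\ne\emptyset\}$. ∎

**Lemma 5.** Let $\Gamma$ have Euler genus at most $h$, where $h\geq 1$, and let at most $h$ of its vertices be called *hubs*. Let $\Gamma'$ be obtained by deleting the hubs and all their neighbours. Then $\tau(\Gamma)=O(h^3)\,\tau(\Gamma')$.

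*Proof.* Put $a=\tau(\Gamma')+1$ and $r=a(2h^2+2h+1)$. A graph of Euler genus at most $h$ with no $r\times r$ grid minor has treewidth $O(hr)$ [2]. So it suffices to exclude this minor.

Suppose $\Gamma$ has a model of it. Since $r\ge(h+1)(a+2)$, there are $a+2$ consecutive rows whose branch sets contain no hub. Split the middle $a$ rows into $2h^2+2h+1$ blocks of size $a\times a$. As $a>\tau(\Gamma')$, the model of each block contains a neighbour of a hub. Hence one hub is adjacent to $2h+3$ blocks.

These blocks, together with that hub and the first and last of the $a+2$ rows, give a $K_{3,2h+3}$ minor. This graph has $2h+6$ vertices and $6h+9$ edges. By Euler's formula, a bipartite graph of Euler genus at most $h$ on $2h+6$ vertices has at most $6h+8$ edges, a contradiction. ∎

### The structure theorem

An *$h$-near-embedding* of a graph $X$ consists of the following data.

- A set $A$ of at most $h$ *apices*.
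- A decomposition $X-A=X_0\cup X_1\cup\dots\cup X_\ell$ with $\ell\le h$. The *vortices* $X_1,\dots,X_\ell$ are pairwise vertex-disjoint.
- An embedding of $X_0$ in a surface of Euler genus at most $h$, and disjoint closed discs $\Delta_1,\dots,\Delta_\ell$. The disc $\Delta_i$ meets the drawing exactly in the vertices of $\Omega_i=V(X_0)\cap V(X_i)$, which lie on its boundary.
- For each $i\ge1$, a path decomposition $(B_x:x\in\Omega_i)$ of $X_i$ of width at most $h$, indexed in the order around $\Delta_i$, with $x\in B_x$.

We call $A\cup V(X_1)\cup\dots\cup V(X_\ell)$ the *protector* of the near-embedding. The *torso* at a node of a tree decomposition is the graph induced by its bag, with each adhesion set at that node made into a clique.

**Structure Theorem** ([14, Theorem 1.4, with one colour]; polynomial bounds from [7, Theorem 1.1]). There are a function $h(k)=\mathrm{poly}(k)$ and an algorithm running in time $2^{\mathrm{poly}(k)}n^{O(1)}$ with the following property. Given $(G,K)$ and $k$, it either certifies $\operatorname{bidim}(G,K)\ge k$, or returns a tree decomposition $(T,\beta)$ of $G$ of adhesion at most $h(k)$ in which each node $t$ satisfies one of the following.

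(i) The node $t$ is a leaf with neighbour $d$, and $K\cap\beta(t)\subseteq\beta(d)$.

(ii) The torso at $t$ comes with an $h(k)$-near-embedding. Its protector contains $K\cap\beta(t)$. It also contains $\beta(t)\cap\beta(d)$ whenever $td\in E(T)$ and some bag on the $d$-side of $td$ has a terminal outside $\beta(t)$.

Both papers use an *annotated torso*, in which these adhesion sets are marked as terminals. The adhesion clause of (ii) is explicit in [14], where $h(k)$ is exponential. The paper [7] constructs the same decomposition with polynomial bounds. Its printed statement spells out the genus bound, but names only $K\cap\beta(t)$ in its last clause. We use the polynomial bound only for the exponent. Given the decomposition, our algorithms for Steiner Tree and Subset TSP take time $n^{O(h(k)^6)}$, whatever $h$ is.

### Protected decompositions

An *$h$-protected decomposition* of $(F,K)$ is a tree decomposition $(J,\beta)$ of $F$ whose adhesion sets are cliques, together with an $h$-near-embedding of each $F[\beta(t)]$. The protector $Z_t$ of this near-embedding must contain $K\cap\beta(t)$ and all adhesion sets at $t$.

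Put $Z=\bigcup_tZ_t$. Then $Z\cap\beta(t)=Z_t$, and every vertex outside $Z$ lies in exactly one bag.

The *skeleton* consists of $K$, the tree $J$, the graph $F[Z]$, and, for each node $t$, the set $Z_t$, the apices, the ordered sets $\Omega_i$ and the vortex bags $B_x$. It contains no information about vertices outside $Z$.

**Lemma 6.** Let $k=\operatorname{bidim}(G,K)$. In time $2^{\mathrm{poly}(k)}n^{O(1)}$ one can compute a positive integer $h=\mathrm{poly}(k)$, a set $C$ with $K\subseteq C\subseteq V(G)$, a graph $F\supseteq G[C]$ on $C$, and an $h$-protected decomposition of $(F,K)$. Moreover, the neighbourhood of each component of $G-C$ is a clique of $F$ of size at most $h$.

*Proof.* Run the Structure Theorem with parameters $1,2,\dots$ until it returns a decomposition. This happens at the latest at $k+1$. Let $h\ge1$ be the resulting bound. If $|K|\le h$, let $F$ be the complete graph on $C=K$, with a single bag consisting of apices.

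Otherwise, let $J$ be a minimal subtree of $T$ whose bags cover $K$. No node of $J$ satisfies (i). Indeed, if such a node were the only node of $J$ then $|K|\le h$, and otherwise it could be removed from $J$.

Let $td\in E(J)$. The $d$-side of $td$ contains a leaf of $J$. By minimality, the bag of that leaf has a terminal lying in no other bag of $J$. So by (ii) the protector at $t$ contains $\beta(t)\cap\beta(d)$.

Let $F$ be the union of the torsos of $(T,\beta)$ at the nodes of $J$, and let $C=V(F)$. Then $F[\beta(t)]$ is the torso at $t$, so we have an $h$-protected decomposition. Each component of $G-C$ lies in the bags of one component of $T-J$. Its neighbourhood therefore lies in the adhesion set joining that component to $J$. ∎

## 3. Threading a path through the protectors

**Proposition 7.** There is a deterministic polynomial-time algorithm that reads only the skeleton of an $h$-protected decomposition of $(F,K)$ and outputs a terminal path $P$ with
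$$\tau(F\cup P)=O(h^5)\,\tau(F-Z).$$

In particular, the same $P$ works for all graphs with the same skeleton.

*Proof.* When a node $t$ is fixed, the symbols $A$, $X_i$, $\Omega_i$, $\Delta_i$ and $B_x$ refer to its near-embedding, and $\Omega=\bigcup_i\Omega_i$.

**Step 1: locating cliques.** Let $R_t=F[Z_t\setminus A]$. A subgraph of $R_t$ with $m\ge1$ vertices has at most $3m+3h$ edges in $X_0$ and at most $hm$ edges in vortices. It thus has at most $7hm$ edges, and so a vertex of degree at most $14h$.

Order $V(R_t)$ by repeatedly removing a vertex of minimum degree. Let $N^+[u]$ consist of $u$ and its later neighbours. Then $|N^+[u]|\le15h$, and every clique of $R_t$ with first vertex $u$ is contained in $N^+[u]$.

**Step 2: an auxiliary tree.** Assign each terminal to one node whose protector contains it. The *items* of a node $t$ are:

- each terminal $v$ assigned to $t$, with $S_v=\{v\}$;
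- each edge $e=tt'$ of $J$, with $S_e=Z_t\cap Z_{t'}$, its adhesion set.

Create a new vertex $y_\iota$ for each item $\iota$. For an edge $e$ of $J$, the single vertex $y_e$ is shared by both ends.

Fix $t$. If $S_\iota\not\subseteq A$, let $u$ be the first vertex of the clique $S_\iota\setminus A$, and *place* $\iota$ at some $x\in\Omega$ with $u\in B_x$.

For each $x\in\Omega$, let $Q_x$ be a path that starts at a new vertex $y_{t,x}$ and then visits the vertices $y_\iota$ of the items placed at $x$. For $i\ge1$, let $L_i$ be the concatenation of the paths $Q_x$, $x\in\Omega_i$, in order. Let $L_0$ be a possibly empty path through the vertices $y_\iota$ of the items of $t$ with $S_\iota\subseteq A$. Concatenate $L_0,\dots,L_\ell$ into one path $Y_t$, using at most $h$ *linking edges*.

Let $Y$ be the union of all paths $Y_t$ and the edges $vy_v$ for $v\in K$. Two paths $Y_t,Y_{t'}$ share one vertex if $tt'\in E(J)$ and are disjoint otherwise. Hence $Y$ is a tree of maximum degree at most four, and every terminal is a leaf of it.

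**Step 3: the path.** Let $P=v_1\dots v_p$ list the terminals in depth-first order of $Y$. This construction uses only the skeleton.

Let $F^+$ be obtained from $F\cup Y$ by joining each $y_\iota$ to all of $S_\iota$. Each edge of $Y$ lies on at most two of the $v_j$–$v_{j+1}$ paths of $Y$. So each nonterminal vertex of $Y$ lies on at most four of them.

For $j<p$, represent $v_j$ by the $v_j$–$v_{j+1}$ path of $Y$ without its last vertex. Represent every other vertex of $F$ by itself. This is a model of $F\cup P$ in $F^+$ with congestion four.

The bags $\beta(t)\cup V(Y_t)$ form a tree decomposition of $F^+$, whose adhesion sets $S_e\cup\{y_e\}$ are cliques. Writing $F_t^+$ for the subgraph induced by the bag of $t$, we get
$$\tau(F\cup P)\le4\max_t\tau(F_t^+).\tag{1}$$

**Step 4: one bag.** Fix $t$. Delete the apices and the linking edges from $F_t^+$. Then $L_0$, if nonempty, is a component. Let $X^*$ be the rest, so that
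$$\tau(F_t^+)\le2h+\max\{2,\tau(X^*)\}.\tag{2}$$

Form a graph $\Gamma$ from $X_0\cup L_1\cup\dots\cup L_\ell$ by identifying $y_{t,x}$ with $x$ for all $x\in\Omega$, and adding for each $i\geq1$ a hub adjacent to all of $L_i$. We can draw $L_i$ along the boundary of $\Delta_i$ and its hub inside $\Delta_i$. So $\Gamma$ has Euler genus at most $h$. Deleting the hubs and their neighbours leaves $X_0-\Omega\subseteq F-Z$. By Lemma 5,
$$\tau(\Gamma)=O(h^3)\,\tau(F-Z).\tag{3}$$

It remains to model $X^*$ in $\Gamma$. For $u,v\in V(R_t)$, define the following subsets of $V(\Gamma)$:
$$I_u=\bigcup_{x:\ u\in B_x}V(Q_x),\qquad M_v=\bigcup_{u:\ v\in N^+[u]}I_u.$$
Every other vertex $v$ of $X^*$ has a corresponding vertex in $\Gamma$, and we let $M_v$ consist of that vertex.

Each $I_u$ is a subpath of some $L_i$, and it contains $u$ if $u\in\Omega$. If $uv\in E(R_t)$, then $I_u\cup I_v$ is connected: either $u$ and $v$ share a vortex bag, or $uv$ is an edge of $X_0$ with both ends in $\Omega$. Since $I_v\subseteq M_v$, each $M_v$ is connected.

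Every edge of $X^*$ is represented:

- Edges of $R_t$ were just treated.
- Edges of $X_0$ and of the paths $L_i$ are present in $\Gamma$, and $v\in M_v$ for all $v\in V(X_0)$.
- Consider an edge $y_\iota v$ with $v\in S_\iota\setminus A$. Let $u$ and $x$ be the vertices used to place $\iota$. Then $v\in N^+[u]$ and $u\in B_x$, so $y_\iota\in V(Q_x)\subseteq I_u\subseteq M_v$.

A vertex of $Q_x$ lies in at most $15h|B_x|+1\le31h^2$ sets of the model. Every other vertex lies in at most one. Thus $\tau(X^*)\le31h^2\,\tau(\Gamma)$. Together with (1)–(3), this proves the proposition. ∎

### Proof of Theorem 3(a)

Apply Lemma 6 and then Proposition 7 to obtain $P$. Let $H\subseteq G$. Adding isolated vertices, we may assume that $H$ is spanning.

Form $H^\circ$ from $H[C]$ by making $N_H(R)$ a clique for each component $R$ of $H-C$. By Lemma 6, we have $H^\circ\subseteq F$ and $|N_H(R)|\le h$. Represent each $v\in C$ by $v$ together with all components of $H-C$ adjacent to it. This is a model of $H^\circ$ in $H$ with congestion $h$, so $\tau(H^\circ)\le h\,\tau(H)$.

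The spanning subgraph $F'=H^\circ\cup F[Z]$ of $F$ inherits a protected decomposition with the same skeleton, and $F'-Z\subseteq H^\circ$. Proposition 7 gives
$$\tau(H^\circ\cup P)=O(h^6)\,\tau(H).$$

Finally, $H\cup H^\circ\cup P$ has a star-shaped tree decomposition with central bag $C$ and leaf bags $V(R)\cup N_H(R)$. Its adhesion sets are cliques, and each leaf bag induces a graph with $\tau\le\tau(H)+h$. Hence $\tau(H\cup P)=O(h^6)\,\tau(H)$. ∎

### Proof of Theorem 3(b)

Fix a model of the $k\times k$ grid with a terminal $r_i$ in the branch set of $(i,i)$ for each $i$. Let $s=\lfloor k^{1/4}\rfloor$. By the Erdős–Szekeres theorem, there are $i_1<\dots<i_{s^2}$ such that the terminals $r_{i_a}$ appear monotonically along $P$.

Number the vertices of the $s\times s$ grid $1,\dots,s^2$ row by row, reversing direction in alternate rows. Consider a vertical edge $ab$, with $a<b$, between rows $j$ and $j+1$. Route it in the large grid from $(i_a,i_a)$ to $(i_b,i_b)$ with one bend. Put the bend at $(i_a,i_b)$ if $j$ is odd, and at $(i_b,i_a)$ otherwise.

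For each parity of $j$, the intervals $[a,b]$ are pairwise disjoint or strictly nested. So routes on the same side of the diagonal are disjoint. Each route meets the diagonal only at its ends, and therefore the routes together form disjoint paths. Taking a spanning tree of each branch set, and one edge of $G$ for each grid edge used, gives a forest $H\subseteq G$.

Represent $a$ by the union of two parts:

- the branch sets of $(i_a,i_a)$ and of the interior of the route from $a$ to the next row, if there is one;
- for $a<s^2$, the subpath of $P$ from $r_{i_a}$ up to but excluding $r_{i_{a+1}}$.

Parts of the same kind are pairwise disjoint. We obtain a model of the $s\times s$ grid in $H\cup P$ with congestion two, so $\tau(H\cup P)\ge s/2$. ∎

## 4. One dynamic program for all the problems

Fix $q\in\{1,2\}$. A *flow instance* consists of a finite set $V\supseteq K$, a terminal path $P$, demands $b:V\to\mathbb Z^q$ vanishing outside $K$, and costs
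$$c_{uv}:\mathbb Z^q\to\mathbb Q_{\ge0}\cup\{\infty\}\qquad(u,v\in V).$$
We require $c_{uv}(0)=0$, $c_{vv}\equiv0$, and subadditivity: $c_{uv}(a+a')\le c_{uv}(a)+c_{uv}(a')$.

A *flow* is a map $x:V\times V\to\mathbb Z^q$, and its cost is $\sum_{u,v}c_{uv}(x_{uv})$. Write $\partial x(v)$ for inflow minus outflow at $v$. The flow is *feasible* if $\partial x=b$.

A *$(w,U)$-lift* is a triple $(H,\varphi,\xi)$ such that:

- $H$ is a digraph, possibly with parallel arcs, with $K\subseteq V(H)$ and $\tau(H\cup P)\le w$;
- $\varphi:V(H)\to V$ is the identity on $K$;
- $\xi:E(H)\to\mathbb Z^q$ has $\partial\xi=b$ on $K$ and $\partial\xi=0$ elsewhere, and $\sum_e\|\xi_e\|_1\le U$.

Its cost is $\sum_{e=uv}c_{\varphi(u)\varphi(v)}(\xi_e)$. The map $\varphi$ need not be injective, and the algorithm is not given the lift.

**Proposition 8.** Given a flow instance and positive integers $w,U$ for which a $(w,U)$-lift of finite cost exists, one can compute in time $(|V|U)^{O(w)}$ a feasible flow that costs no more than any $(w,U)$-lift. Its entries have absolute value at most $U^2$.

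*Proof.* Assume $b\ne0$. A *state* is a map $z:V\to\{-U,\dots,U\}^q$ that agrees with $b\cdot\mathbf 1_S$ outside at most $w$ vertices, for some union $S$ of at most $w+1$ subpaths of $P$. There are $(|V|U)^{O(w)}$ states, and they can be listed within that time.

For states $z$ and $2\le i\le U$, compute
$$f_1(z)=\min\{c_{uv}(a):\ z=a(\mathbf 1_v-\mathbf 1_u),\ \|a\|_\infty\le U\},$$
$$f_i(z)=\min\{f_j(z')+f_{i-j}(z''):\ 1\le j<i,\ \ z',z''\text{ states},\ \ z=z'+z''\},$$
where $\min\emptyset=\infty$.

If $f_i(z)$ is finite, backtracking gives $i$ flows, each supported on a single pair. Their sum $x$ satisfies $\partial x=z$ and has entries at most $iU$ in absolute value. By subadditivity it costs at most $f_i(z)$. We return the flow obtained from $\min_if_i(b)$.

Now fix a lift $(H,\varphi,\xi)$. Take a rooted tree decomposition of $H\cup P$ with bags of size at most $w$. By duplicating bags, we may assume that every node has at most two children, and that each arc with $\xi_e\ne0$ is assigned to its own leaf, whose bag contains both its ends. There are at most $U$ such arcs.

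For a node $s$, let $E_s$ be the set of arcs assigned to its subtree, and put
$$z_s=\sum_{e=uv\in E_s}\xi_e\,(\mathbf 1_{\varphi(v)}-\mathbf 1_{\varphi(u)}).$$

We claim that $z_s$ is a state. Its entries are at most $U$ in absolute value. Let $B$ be the bag of $s$. A vertex outside $B$ either occurs only in bags below $s$, or occurs in none of them. In the first case $E_s$ contains all its arcs of nonzero flow, and in the second case it contains none.

Let $S$ be the set of terminals of the first kind. It is a union of components of $P-B$, hence of at most $w+1$ subpaths. Now $\partial(\xi|_{E_s})-b\cdot\mathbf 1_S$ is supported on $B$, and $\varphi$ fixes $K$. So $z_s-b\cdot\mathbf 1_S$ is supported on $\varphi(B)$, which proves the claim.

At a node with children, $E_s$ is the disjoint union of their arc sets and $z_s$ is the sum of their states. By induction, whenever $E_s\ne\emptyset$, the value $f_{|E_s|}(z_s)$ is at most the cost of the arcs in $E_s$. At the root $z_s=b$. ∎

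## 5. Proof of Theorem 1

Feasibility of each problem can be tested in polynomial time, so assume that a solution exists. Compute $h$, $C$, $F$ and $P$ by Lemma 6 and Proposition 7. By the proof of Theorem 3(a), every forest $T\subseteq G$ satisfies
$$\tau(T\cup P)=O(h^6).\tag{4}$$
Pairs $u\ne v$ with no specified cost have $c_{uv}(a)=\infty$ for all $a\ne0$.

### Directed Steiner Tree

Split each vertex $v$ into $v^-$ and $v^+$, joined by an arc $v^-v^+$ carrying the weight of $v$. Replace each arc $uv$ by $u^+v^-$, with the same weight. Identify $r$ with $r^-$, and every other terminal $v$ with $v^+$.

Take $q=1$. Put $b(r)=1-|K|$, and $b(v)=1$ at the other terminals. Each arc costs $0$ for zero flow, its weight for positive flow, and $\infty$ for negative flow. These costs are subadditive.

The support of a feasible flow of finite cost contains a path from $r$ to every other terminal. Indeed, the set of unreachable vertices has no inflow, so it cannot have positive demand. These paths yield an arborescence in $D$ whose weight is at most the cost of the flow.

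Conversely, let $T$ be an optimal arborescence and let $T'$ be its split version. Sending one unit along $T'$ from $r$ to each other terminal costs at most the weight of $T$. Mapping $v^\pm$ to $v$ gives a model of $T'\cup P$ in $T\cup P$ with congestion two. By (4), we have a lift with $w=O(h^6)$ and $U=2n^2$. Proposition 8 finds an optimum in time $n^{O(h^6)}$.

### Concave-cost flow

Take $q=1$. Use the given cost for nonnegative flow on an arc, and $\infty$ for negative flow. A concave function on $[0,\infty)$ that vanishes at $0$ is subadditive.

Every point of the flow polyhedron $\{x\ge0:\partial x=b\}$ is a convex combination of its vertices plus a nonnegative vector. The costs are nondecreasing and concave, so some vertex is optimal. A vertex is integral, is supported on a forest, and has entries at most $\|b\|_1$. By (4), it is a lift with $w=O(h^6)$ and $U=n\|b\|_1$. Apply Proposition 8.

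### Directed Subset TSP

Let $d(u,v)$ be the distance in $D$, and let OPT be the optimal length. Take $V=V(D)$ and $q=2$, and fix $r\in K$. Put $b(r)=(1-|K|,0)$, and $b(v)=(1,0)$ at the other terminals. For $u\ne v$, define
$$c_{uv}(a,m)=\begin{cases}0&\text{if }(a,m)=(0,0),\\ m\,d(u,v)&\text{if }m\ge1,\\ \infty&\text{otherwise.}\end{cases}$$
These costs are subadditive.

**From flows to tours.** Take a feasible flow of finite cost, ignoring the pairs $(v,v)$. Its second coordinates are the arc multiplicities of a digraph on $V$ in which every indegree equals the corresponding outdegree. This digraph contains every pair with nonzero first coordinate, so each of its components has total demand zero. No nonempty proper subset of $K$ has total demand zero, so one component contains $K$. An Euler tour of that component, expanded into shortest paths, is a solution of length at most the cost of the flow.

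It remains to construct a lift of cost at most OPT. An optimal walk may cover a subgraph of large treewidth, so we first uncross it outside the protectors.

**Projecting to $F$.** Take an optimal closed walk consisting of at most $n$ shortest paths. It has at most $n^2$ arcs. Keep only its visits to $C$, and merge consecutive visits to the same vertex. By Lemma 6, consecutive remaining vertices are adjacent in $F$. Taking one arc for each consecutive pair gives a connected Eulerian digraph $W$. It contains $K$, its underlying graph lies in $F$, and its total $d$-length is at most OPT.

**Uncrossing.** Each $v\in V(W)\setminus Z$ lies in a single bag and is drawn in the surface of that bag. Every arc at $v$ either corresponds to an embedded edge or has an apex as its other end. Draw the arcs of the first kind as parallel curves along their edges.

Replace $v$ by a small circle around it. For each arc at $v$, put one new vertex on the circle, called a *port*, which becomes the end of that arc. For a drawn arc, the port is the point where the arc meets the circle. Ports of arcs to or from apices are placed at arbitrary other points.

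There are equally many incoming and outgoing ports. Match them by noncrossing chords, by repeatedly pairing two unmatched ports of opposite type that are consecutive among the unmatched ports. Direct each chord from its incoming port to its outgoing port.

Do this for all $v\in V(W)\setminus Z$. Every port now has indegree and outdegree one, and degrees in $Z$ are unchanged.

The result may be disconnected, but adding all circle segments between consecutive ports would connect it. So add such segments one at a time, each joining two different components, until it is connected. Represent each added segment by two opposite arcs. Call the resulting digraph $H$. It is connected and Eulerian, contains $K$, and has at most $4n^2$ arcs.

**Bounding the width.** In the underlying graph of $H$, every added segment is a bridge. Without these segments, $H-Z$ has maximum degree at most two. Thus each block of $H-Z$ is a vertex, an edge or a cycle, and $\tau(H-Z)\le3$.

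Let $F'$ be the union of $F[Z]$ and the underlying graph of $H$. Give node $t$ the bag consisting of $Z_t$ and the ports of the vertices of $\beta(t)\setminus Z_t$. All new curves avoid the vortex discs and were drawn without crossings. So this is an $h$-protected decomposition of $(F',K)$ with the same skeleton as that of $F$. Since $F'-Z=H-Z$, Proposition 7 gives $\tau(H\cup P)=O(h^5)$.

**The lift.** Let $\varphi$ map each port to the vertex it replaced, and fix all other vertices. Let the second coordinate of $\xi$ be $1$ on every arc of $H$. For the first coordinate, route the demands along a spanning tree of $H$, using negative values against the direction of an arc. These values are at most $n$ in absolute value.

Chords and segments cost nothing, because $c_{vv}\equiv0$. The other arcs cost the $d$-length of $W$ in total. We have a lift of cost at most OPT with $w=O(h^5)$ and $U=8n^3$. Proposition 8 completes the proof of Theorem 1. ∎

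## 6. The dichotomy and its limits

**Proof of Theorem 2.** Every planar graph is a minor of a grid. Hence every planar rooted graph is a rooted minor of a grid in which all vertices are terminals. If $\mathcal C$ omits a planar rooted graph, it therefore has bounded bidimensionality, and Theorem 1 applies.

Otherwise $\mathcal C$ contains all planar rooted graphs. Steiner Tree is NP-hard on these [5]. So is Subset TSP, which with unit weights and $K=V(G)$ decides planar Hamiltonicity [6]. The directed problems contain the undirected ones. ∎

Two features of Theorem 1 cannot be removed.

*The exponent must grow with $k$.* For $k\ge3$, each face in a plane embedding of the $k\times k$ grid meets at most four of its $(k-2)^2$ interior vertices. Taking rooted minors does not increase the number of faces needed to cover the terminals. So terminals on $f$ faces have bidimensionality at most $2\sqrt f+2$. Under the Exponential Time Hypothesis, Steiner Tree has no $g(f)n^{o(\sqrt f)}$ algorithm for any computable $g$ [10]. It therefore has no $g(k)n^{o(k)}$ algorithm. Whether a linear exponent is achievable remains open.

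*Part 3 must be pseudo-polynomial, unless P = NP.* Take sinks with positive demands $a_1,\dots,a_m$ and two sources, each supplying half of the total. Join both sources to every sink, and charge $1$ for each arc used. A flow of cost $m$ exists exactly when the $a_i$ split into two parts of equal sum. The underlying graph $K_{2,m}$ has bidimensionality at most two.
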